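\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\Hc}{\mathcal H}\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}\newcommand{\Ec}{\mathcal E}
\newcommand{\hS}{\widehat S}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\jap}[1]{\langle #1\rangle}
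\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}{\smallskip\noindent$\bullet$\quad}

\begin{document}

\title{Inviscid damping for steady Euler flows without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove linear inviscid damping, with the optimal rates, for steady solutions of the planar Euler equation which need not be parallel or circular. We assume that the gradient of the steady vorticity is carried by closed streamlines with monotone period. If the flow is linearly stable then, up to finitely many neutral modes, the velocity decays like $t^{-1}$ and its component across the streamlines like $t^{-2}$. The proof rests on estimates for products of resolvents in which the Biot--Savart law acts as an inserted weight.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

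Let $D\subset\R^2$ be a bounded connected open set with smooth boundary. Let $u_0=\nabla^\perp\psi_0$ be a steady solution of the incompressible Euler equation, smooth on $\overline D$ and tangent to $\partial D$, with vorticity $\omega_0=\Delta\psi_0$. We study the linearized equation
\begin{equation}\label{euler}
\begin{cases}
\partial_t\omega+u_0\cdot\nabla\omega+u\cdot\nabla\omega_0=0 & \text{on }\R_+\times D,\\
u=\nabla^\perp\psi,\quad \psi=-G\omega, & \\
\omega|_{t=0}=f .
\end{cases}
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$, and $G$ is the Green operator for flows with no circulation around the holes of $D$. More precisely, let $\Ec$ be the space of functions in $H^1(D)$ which vanish on the outer component of $\partial D$ and are constant on each of the others. Then $G\omega\in\Ec$ is defined by $\innp{\nabla G\omega}{\nabla\varphi}=\innp{\omega}{\varphi}$ for all $\varphi\in\Ec$. The flow $u_0$ shears the vorticity towards small scales, and this is expected to make $u(t)$ decay. Our aim is to prove this \emph{inviscid damping}, with rates, when $u_0$ has no symmetry.

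For monotone shear flows the optimal rates are $t^{-1}$ for the velocity and $t^{-2}$ for its component normal to the streamlines. They are due to Wei, Zhang and Zhao \cite{WZZ18}, after perturbative results of Zillinger \cite{Zi}. We refer to \cite{WZZ19} for shear flows with critical points, to \cite{BCV,IJ22} for radial vortices, and to \cite{GNRS} for an approach by Mourre's method. Estimates of arbitrary order are proved in \cite{Jia} when $\omega_0$ is constant near the walls. This is also the setting of the nonlinear theorems \cite{IJ23,MZ}, which extend \cite{BM}.

In all these papers $u_0$ is parallel or circular, and separation of variables reduces the linear problem to an ordinary differential equation. In a general domain steady flows are of neither type (see \cite{CDG} for constructions), and much less is known. Lin and Zeng \cite{LZ} deduced from the RAGE theorem a decay in time average, with no rate, for a class which includes non-parallel flows. Rates are known for a passive scalar, that is, without the term $u\cdot\nabla\omega_0$ \cite{BCM}, and for some inhomogeneous equilibria of Vlasov equations \cite{FHR,HS}. To our knowledge, no rate has been obtained for \eqref{euler} without symmetry when $\omega_0$ is not constant.

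\medskip

We now describe the flows that we consider. We assume that $\supp\nabla\omega_0$ is contained in an open set $\Ac\Subset D$ which is a finite union of disjoint annuli, filled by closed streamlines on which $u_0\neq0$. Action-angle variables $(\theta,y)$ identify $\Ac$ with $\T\times I$, where $I$ is a finite union of disjoint open intervals. In these variables $dx_1\wedge dx_2=dy\wedge d\theta$, the functions $\psi_0$ and $\omega_0$ only depend on $y$, and $u_0\cdot\nabla=b(y)\partial_\theta$ with $b=\psi_0'$. We ask that the period $2\pi/\abs b$ have no critical point. Our geometric assumption is thus
\begin{equation}\label{twist}
\supp\nabla\omega_0\subset\Ac\Subset D,\qquad b\neq0\ \text{ and }\ b'\neq0\ \text{ on }I .
\end{equation}
Nothing is required outside $\Ac$, where $u_0$ may have stagnation points and separatrices. For instance \eqref{twist} allows several vortices of arbitrary shape with uniform cores.

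We set $q=\omega_0'/b$, so that $q=F'(\psi_0)$ if $\omega_0=F(\psi_0)$. We fix a finite union $J\subset I$ of non-trivial compact intervals which contains $\supp q$, and we set $K=\T\times J$. We also fix a real $\chi\in C_0^\infty(I)$ equal to 1 near $J$. The average of $\omega$ on each streamline of $\Ac$ is conserved. We denote by $\Pi$ the projection which removes the average in $\theta$, and we set
\[
\Hc^s=\{v\in H^s(\T\times\R)\,:\,\supp v\subset K,\ \Pi v=v\},\qquad \Hc^\infty=\bigcap_{s\in\R}\Hc^s .
\]
The norm of $H^s(\T\times\R)$ is denoted by $\nr\cdot_s$. With $D_\theta=-i\partial_\theta$, the equation \eqref{euler} for $f\in\Hc^s$ reads
\begin{equation}\label{def-L}
(\partial_t+iL)\omega=0,\qquad L=L_0(1+q\Gamma),\quad L_0=bD_\theta,\quad \Gamma=\Pi\chi G\chi\Pi .
\end{equation}
Since $qL_0\Gamma$ is bounded, $e^{-itL}$ is a strongly continuous group on each $\Hc^s$. Eigenvalues of $L$ are understood in $\Hc^0$. The perturbations obtained by rearranging $\omega_0$ are of the form $\nabla^\perp\xi\cdot\nabla\omega_0=qh$ with $\Pi h=h$, and we only require stability for these.

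\begin{definition}\label{def-stable}
We say that $u_0$ is \emph{stable} if $0$ is not an eigenvalue of $L$ and there exists $C\geq0$ such that $\nr{e^{-itL}(qh)}_{L^2}\leq C\nr h_{L^2}$ for all $t\geq0$ and all $h\in L^2(K)$ with $\Pi h=h$.
\end{definition}

Our main statement says that a stable flow is damped, up to finitely many modes.

\begin{theorem}[Inviscid damping]\label{th-main}
Assume that \eqref{twist} holds and that $u_0$ is stable. Then $L$ has finitely many real eigenvalues $\lambda$, and their eigenspaces are finite dimensional subspaces of $\Hc^\infty$. Every $f\in\Hc^\infty$ can be written as
\[
f=f^c+\sum_\lambda P_\lambda f,\qquad P_\lambda f\in\ker(L-\lambda),
\]
in such a way that $\omega^c(t)=e^{-itL}f^c$ has the following properties for $t\geq0$.
\begin{enumerate}[\rm(i)]
\item For all $n\in\N$ we have $\nr{\omega^c(t)}_{-n}\leq C_n\jap t^{-n}\nr f_{n+2}$.
\item There exists $\omega_\infty\in\Hc^0$ such that $\nr{\omega^c(t)-e^{-itL_0}\omega_\infty}_0\leq C\jap t^{-1}\nr f_4$.
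\item If $f^c\neq0$, then $\omega_\infty\neq0$ and $\nr{\omega^c(t)}_{-n}\geq c_n\jap t^{-n}$ for some $c_n>0$.
\end{enumerate}
The constants $C_n$ and $C$ do not depend on $f$. If $L$ has no real eigenvalue, then $\nr f_{n+2}$ and $\nr f_4$ can be replaced by $\nr f_n$ and $\nr f_2$.
\end{theorem}

\begin{corollary}\label{cor-vel}
In this setting, $\psi^c=-G\omega^c$ and $u^c=\nabla^\perp\psi^c$ satisfy
\begin{gather*}
\nr{u^c(t)}_{L^2(D)}\leq C\jap t^{-1}\nr f_3,\\
\nr{\psi^c(t)}_{L^2(D)}+\nr{u^c(t)\cdot\nabla\psi_0}_{L^2(D)}\leq C\jap t^{-2}\nr f_4 .
\end{gather*}
The rates for $u^c$ and $\psi^c$ are attained whenever $f^c\neq0$. Outside any neighborhood of $K$, the field $u^c(t)$ and its derivatives decay faster than any power of $t$.
\end{corollary}

We can also let $\nabla\omega_0$ reach the walls. Suppose that $D$ is doubly connected and that $u_0$ does not vanish on $\overline D$. Then the action-angle variables identify $\overline D$ with $K=\T\times J$ for a compact interval $J$. We define $L$ by \eqref{def-L} with $\chi=1$, and Definition \ref{def-stable} is unchanged.

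\begin{theorem}[Flows without stagnation point]\label{th-wall}
In this situation, assume that $b'\neq0$ on $J$, that $u_0$ is stable and that $L$ has no real eigenvalue. Then there exists $C\geq0$ such that for $f\in H^1(D)$ with $\Pi f=f$ and $t\geq0$ we have
\[
\nr{u(t)}_{L^2(D)}\leq C\jap t^{-1}\nr f_{H^1(D)} .
\]
\end{theorem}

The next result shows that the classical criteria of Arnold \cite{Ar} imply our stability assumption. In particular, Theorem \ref{th-main} applies under these criteria with no further spectral hypothesis. We set $\Lambda=\nr G_{\mathcal L(L^2(D))}^{-1}$.

\begin{proposition}\label{prop-ex}
\begin{enumerate}[\rm(i)]
\item In both settings, $u_0$ is stable if $q\geq0$ or if $-\Lambda<q\leq0$.
\item Every doubly connected $D$ carries stable flows which satisfy \eqref{twist}, with $q\not\equiv0$ and no real eigenvalue. If $D$ is close to a round annulus in the smooth topology, it also carries flows as in Theorem \ref{th-wall} with $q>0$ on $\overline D$.
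\end{enumerate}
\end{proposition}

\begin{remark}
The conditions on the averages and on the circulations are only a normalization. Suppose that $f$ is smooth and supported in $K$, with average $\bar f=f-\Pi f$. Suppose also that $\psi=-G\omega+\psi_1$, where the fixed harmonic function $\psi_1$ carries the circulations. The operator $1+q\Gamma$ is invertible on $\Hc^\infty$ (see Section \ref{sec-res}). If $(1+q\Gamma)v=q\Pi(\psi_1-G\bar f)$, then $\bar f+v$ is a steady solution, and subtracting it brings us back to Theorem \ref{th-main}.
\end{remark}

Our results are linear. They do not cover stagnation points or separatrices inside $\supp\nabla\omega_0$, and we do not prove the rate $t^{-2}$ in the setting of Theorem \ref{th-wall}.

\medskip

Theorem \ref{th-main} is deduced from estimates for $(L-z)^{-1}$ when $z\in\C_+=\{\Im z>0\}$ approaches the real axis. They involve the operators
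\begin{equation}\label{def-X}
X=\chi\,\frac b{b'}\,\partial_y,\qquad \hS=z\partial_z+X,\qquad S=t\partial_t-X .
\end{equation}

\begin{theorem}[Resolvent estimates]\label{th-res}
Assume that \eqref{twist} holds and that $u_0$ is stable. Then $\C_+$ is in the resolvent set of $L$. The real eigenvalues are finite in number, with finite dimensional eigenspaces contained in $\Hc^\infty$. For each of them the limit
\[
P_\lambda f=\lim_{\mu\searrow0}\,-i\mu(L-\lambda-i\mu)^{-1}f
\]
exists in $\Hc^{-1}$ and defines a bounded projection of $\Hc^1$ onto $\ker(L-\lambda)$. If $f\in\Hc^\infty$ and all the $P_\lambda f$ vanish, then for $n\in\N$
\begin{equation}\label{est-res}
\sup_{\mu>0}\int_{\Im z=\mu}\big\Vert\hS^n(L-z)^{-1}f\big\Vert_{-1}^2\abs{dz}\leq C_n\nr f_{n+2}^2 .
\end{equation}
If there is no real eigenvalue, $\nr f_{n+2}$ can be replaced by $\nr f_n$.
\end{theorem}

The difficulty is the following. Let $R_0(z)=(L_0-z)^{-1}$. The derivatives of $(L-z)^{-1}$ are built from products in which powers of $R_0(z)$ alternate with $\Gamma$. To bound $R_0(z)^{n+1}$ from $H^s$ to $H^{-s}$ up to the real axis one needs $s>n+\frac12$, whereas $\Gamma$ only gains two derivatives. Already for $n=1$, these products cannot be estimated factor by factor.

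The way out is to commute these products with $\hS$. We express this in the language of inserted weights, introduced by Royer \cite[Section 2]{Ro} for the damped wave equation, within the commutator method of \cite{Mo,JMP}. An operator which stands between two resolvents and commutes well with the conjugate operator can be used as a \emph{weight}, and whatever else the product requires can be supplied at its two ends. In \cite{Ro} the inserted weight is the absorption index. Here it is the Biot--Savart operator $\Gamma$. Since $L$ is in general neither self-adjoint nor dissipative, we do not apply the theorem of \cite{Ro}. We prove instead a commutator estimate which is stable under inversion.

The choice of the conjugate operator is what allows us to dispense with symmetry. For shear flows, Wei, Zhang and Zhu \cite{WZZhu} obtain decay by combining a space-time estimate with a vector field such as $\partial_y+tb'\partial_\theta$. We borrow this general scheme, but not the vector field. Its commutator with $\Gamma$ involves $t[\partial_\theta,\Gamma]$, which vanishes for parallel and circular flows and grows with $t$ in general. On the other hand we have $[X,L_0]=L_0$ on $K$, so $X$ plays the role of the generator of dilations. The operators $S$ and $\hS$ are then the analogues of the scaling fields used for the wave equation, for instance in \cite{Ta}, and their commutators with $\Gamma$ do not depend on $t$ or $z$.

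\medskip

Section \ref{sec-weights} contains the estimates for products with inserted weights. We use them in Section \ref{sec-res} to prove Theorem \ref{th-res}. In Section \ref{sec-time} we return to the time dependent problem and prove Theorem \ref{th-main}, Corollary \ref{cor-vel} and Proposition \ref{prop-ex}. Theorem \ref{th-wall} is proved in Section \ref{sec-wall}.

\section{Products of resolvents with inserted weights}\label{sec-weights}

We begin with a single free resolvent. Let $a\in C^\infty(\R)$ be supported in $J$. For $z\notin\R$ we set
\[
B_a(z)=aL_0R_0(z).
\]
This operator multiplies the $k$-th Fourier coefficient in $\theta$ by $akb/(kb-z)$. Since $\abs b$ is bounded below on $J$, it maps $H^s$ to $\Hc^s$ for all $s$ and is holomorphic in $z$.

\begin{lemma}\label{lem-free}
\begin{enumerate}[\rm(i)]
\item The operators $R_0(z):\Hc^1\to\Hc^{-1}$ and $B_a(z):H^1\to\Hc^{-1}$ extend to bounded and norm continuous functions on $\overline{\C_+}$. Moreover $B_a(z)$ is compact, its norm is at most $C\nr a_{C^1}$, and it goes to $0$ as $\abs z\to\infty$.
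\item For $f\in\Hc^0$ and $g\in L^2(\R_+,\Hc^1)$ we have
\begin{gather}
\sup_{\mu>0}\int_{\Im z=\mu}\nr{R_0(z)f}_{-1}^2\abs{dz}\lesssim\nr f_0^2,\label{kato1}\\
\sup_{t\geq0}\Big\Vert\int_0^te^{isL_0}D_\theta g(s)\,ds\Big\Vert_0\lesssim\nr g_{L^2(\R_+,\Hc^1)} .\label{kato2}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
All the operators act separately on each mode $k\neq0$ and on each component of $I$. There we take $r=b(y)$ as a variable. For functions supported in $\supp\chi$, this changes the Sobolev norms by factors which are bounded uniformly in $k$. We denote by $\widehat{\phantom g}$ the Fourier transform in $r$.

\step Let $N_k(g)^2=\nr{g'}_{L^2(\R)}^2+k^2\nr g_{L^2(\R)}^2$ and $\sigma\in\{0,\frac14\}$. The Cauchy--Schwarz inequality gives $\int\abs\eta^\sigma\abs{\hat g(\eta)}d\eta\lesssim\abs k^{\sigma-\frac12}N_k(g)$. Since the Fourier transform of a product is a convolution,
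\[
\int_\R\abs t^\sigma\abs{\innp{e^{-itkr}g}h}dt=\abs k^{-1-\sigma}\int_\R\abs\eta^\sigma\big\vert\widehat{g\bar h}(\eta)\big\vert\,d\eta\lesssim k^{-2}N_k(g)N_k(h).
\]
We have $R_0(z)=i\int_0^\infty e^{itz}e^{-itL_0}dt$. Hence the $k$-th block of $R_0(z)$, from $H^1$ to $H^{-1}$, is bounded and H\"older continuous on $\overline{\C_+}$ with constants $O(k^{-2})$. For $B_a(z)$ the constants are $O(\abs k^{-1}\nr a_{C^1})$. The blocks are mutually orthogonal, so we get the uniform bounds and the continuity.

For fixed $k$ the multiplier $akb/(kb-z)$ goes to $0$ uniformly as $\abs z\to\infty$. With the bound $O(\abs k^{-1})$, this shows that $B_a(z)\to0$. For $z\in\C_+$ the operator $B_a(z):H^1\to\Hc^{-1}$ is compact by Rellich's theorem, and the same holds for real $z$ by continuity.

\step For $f_k\in L^2(\R)$ we have
\[
\int_\R\int_\R\frac{k^2\vert\hat f_k(\eta+kt)\vert^2}{k^2+\eta^2}\,d\eta\,dt=\pi\Vert\hat f_k\Vert_{L^2}^2 .
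\]
Summing over $k$, we obtain $\int_\R\nr{e^{-itL_0}D_\theta f}_{-1}^2dt\lesssim\nr f_0^2$. This gives \eqref{kato2} by duality, and \eqref{kato1} by Plancherel's theorem since $\abs k\geq1$.
\end{proof}

We call \emph{weight} an operator $W=\Pi W_0\Pi$, where $W_0$ is a pseudodifferential operator of order $-2$ on $\T\times\R$ with compactly supported kernel. A weight maps $H^s$ to $H^{s+2}$. Since $\Pi$ commutes with $X$ and $D_\theta$, the commutators $[X,W]$ and $[D_\theta,W]$ are again weights. In the interior of $D$ the kernel of $G$ differs from the fundamental solution of $-\Delta$ by a smooth function, so $\Gamma$ is a weight.

For a family of operators $A(z)$ we set
\[
\delta A=[\hS,A]=z\partial_zA+[X,A].
\]
On $J$ we have $Xb=b$, so $\hS$ acts on functions of $(z,b)$ as Euler's vector field. By homogeneity,
\begin{equation}\label{cov}
\delta B_a=B_{Xa}\qquad\text{and}\qquad\hS\big(R_0(z)f\big)=R_0(z)(X-1)f\quad\text{for }f\in\Hc^\infty .
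\end{equation}

\begin{definition}
Let $\Oc\subset\C_+$ be open. Let $A(z)$ be holomorphic on $\Oc$ with values in $\mathcal L(\Hc^s)$ for every $s$. We say that $A$ is \emph{admissible} on $\Oc$ if for all $j\in\N$ the operator $\delta^jA(z)$ is bounded on $\Hc^{-1}$, uniformly in $z\in\Oc$.
\end{definition}

The identity is admissible. So is any finite sum of operators $v\mapsto\innp v{e'}e$ with $e\in\Hc^\infty$ and $e'\in C_0^\infty(\T\times\R)$. We call such a sum a \emph{smooth operator of finite rank}.

\begin{proposition}\label{prop-weights}
\begin{enumerate}[\rm(i)]
\item If $W$ is a weight, then $B_a(z)W$ is admissible on $\C_+$.
\item Sums and products of admissible families are admissible. If $A$ is admissible, if $A(z)$ is invertible on every $\Hc^s$, and if $A(z)^{-1}$ is uniformly bounded on $\Hc^{-1}$, then $A^{-1}$ is admissible.
\item Let $A$ be admissible on $\Oc$ and $n\in\N$. There exists $C\geq0$ such that for any holomorphic $g:\Oc\to\Hc^\infty$ we have on $\Oc$
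\[
\big\Vert\hS^n(Ag)\big\Vert_{-1}+\nr{(z\partial_z)^n(Ag)}_{-1-n}\leq C\sum_{j\leq n}\big\Vert\hS^jg\big\Vert_{-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\delta$ is a derivation. By \eqref{cov} we have $\delta(B_aW)=B_{Xa}W+B_a[X,W]$, so $\delta^j(B_aW)$ is a finite sum of operators of the same form as $B_aW$. In each of them the weight maps $\Hc^{-1}$ to $H^1$, and Lemma \ref{lem-free} brings us back to $\Hc^{-1}$. This gives (i).

Statement (ii) follows by induction from the Leibniz rule and from $\delta(A^{-1})=-A^{-1}(\delta A)A^{-1}$.

For (iii), the first term is estimated with $\hS^n(Ag)=\sum_j\binom nj(\delta^{n-j}A)\hS^jg$. For the second we expand $(z\partial_z)^n=(\hS-X)^n$, using that $\hS$ and $X$ commute, and we note that $X^l$ maps $\Hc^{-1}$ to $\Hc^{-1-l}$.
\end{proof}

In particular, for any weights $W_1,\dots,W_\nu$ and any $n$ we have
\[
\nr{(z\partial_z)^n\,B_{a_1}(z)W_1\cdots B_{a_\nu}(z)W_\nu R_0(z)f}_{-1-n}\lesssim\nr f_{n+1}.
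\]
The inserted weights only have to pay for one resolvent each. The cost of the $n$ derivatives is moved to the ends of the product, and the exponents there do not depend on $\nu$.

\section{Uniform resolvent estimates}\label{sec-res}

Here we prove Theorem \ref{th-res}. We use the factorization
\begin{equation}\label{def-T}
L-z=(L_0-z)T(z),\qquad T(z)=1+B_q(z)\Gamma .
\end{equation}
By Proposition \ref{prop-weights}, $T$ is admissible on $\C_+$. By Lemma \ref{lem-free}, it extends to a continuous family of Fredholm operators of index $0$ on $\Hc^{-1}$ for $z\in\overline{\C_+}$, and it tends to $1$ at infinity.

When $z\in\C_+$ or $z=0$, the operator $T(z)-1$ maps $\Hc^s$ to $\Hc^{s+2}$. For such $z$, $T(z)$ has index $0$ on each $\Hc^s$ and its kernel is contained in $\Hc^\infty$. It is therefore invertible on all the spaces $\Hc^s$ as soon as it is invertible on one of them. The same holds if we add to $T(z)$ a smooth operator of finite rank.

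Since $0$ is not an eigenvalue of $L$, the operator $T(0)=1+q\Gamma$ is invertible. As $L_0^{-1}$ is bounded on $\Hc^s$, we obtain
\begin{equation}\label{L-inv}
\nr v_s\lesssim\nr{Lv}_s\qquad\text{for }s\in\R\text{ and }v\in\Hc^\infty .
\end{equation}

\subsection{The upper half-plane}

\begin{lemma}\label{lem-upper}
For $z\in\C_+$ the operator $T(z)$ is invertible, and for $g\in\Hc^{-1}$ we have
\[
\nr{T(z)^{-1}g-g}_0\leq\frac C{\Im z}\nr g_{-1}.
\]
\end{lemma}

\begin{proof}
Let $h=L_0\Gamma g$, so that $\nr h_{L^2}\lesssim\nr g_{-1}$. By stability, $w=-i\int_0^\infty e^{itz}e^{-itL}(qh)\,dt$ is well defined and $\nr w_0\lesssim\nr g_{-1}/\Im z$. We have $(L-z)w=-qL_0\Gamma g$. Applying $R_0(z)$ we get $T(z)w=-B_q(z)\Gamma g$, that is, $T(z)(g+w)=g$. Thus $T(z)$ is onto, and hence invertible.
\end{proof}

It follows that $(L-z)^{-1}=T(z)^{-1}R_0(z)$ for $z\in\C_+$. Let $\Sigma$ be the set of $\lambda\in\R$ such that $T(\lambda)$ is not invertible on $\Hc^{-1}$. It is compact and does not contain $0$.

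If $v\in\Hc^0$ and $Lv=\lambda v$ with $\lambda\in\R$, then $T(\lambda+i\mu)v=-i\mu R_0(\lambda+i\mu)v$. This goes to $0$ in $L^2$ as $\mu\searrow0$, by dominated convergence. Therefore
\begin{equation}\label{incl}
\ker(L-\lambda)\subset\ker T(\lambda).
\end{equation}

\subsection{Singularities on the real axis}

Let $\lambda\in\Sigma$ and $m=\dim\ker T(\lambda)$. We reduce the problem near $\lambda$ to an $m\times m$ matrix by the usual Schur complement argument.

Since the index is $0$, there is an operator of rank $m$ whose sum with $T(\lambda)$ is invertible. By density of smooth functions we can take it of the form $E_+E_-$, where $E_+:\C^m\to\Hc^\infty$ is injective and $E_-v=(\innp v{e_j})_{1\leq j\leq m}$ with $e_j\in C_0^\infty(\T\times\R)$. We set
\[
A(z)=T(z)+E_+E_-,\qquad M(z)=1-E_-A(z)^{-1}E_+ .
\]
Let $\Oc_\lambda\subset\C_+$ be a small open half-disc centered at $\lambda$, whose closure avoids $0$. Then $A^{-1}$ is continuous on $\overline{\Oc_\lambda}$, so it is admissible on $\Oc_\lambda$. By Proposition \ref{prop-weights}(iii), all the derivatives of $M$ are bounded on $\Oc_\lambda$. Direct computations give
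\begin{equation}\label{schur}
TA^{-1}E_+=E_+M,\qquad T^{-1}=A^{-1}+A^{-1}E_+M^{-1}E_-A^{-1},
\end{equation}
the second identity being valid wherever $M$ is invertible. On $\Oc_\lambda$ this is the case, and $M^{-1}=1+E_-T^{-1}E_+$. By Lemma \ref{lem-upper},
\begin{equation}\label{M-inv}
\nr{M(\lambda+i\mu)^{-1}}\lesssim\mu^{-1}.
\end{equation}

For $v\in\ker T(\lambda)$ we have $v=A(\lambda)^{-1}E_+E_-v$. Thus $E_-$ is a bijection from $\ker T(\lambda)$ to $\C^m$, with inverse $A(\lambda)^{-1}E_+$. In particular $M(\lambda)=0$.

\begin{lemma}\label{lem-eig}
We have $\ker T(\lambda)=\ker(L-\lambda)$, and this space is contained in $\Hc^\infty$.
\end{lemma}

\begin{proof}
\step Let $v=A(\lambda)^{-1}E_+c$ with $c\in\C^m$. For $z=\lambda+i\mu$ we set $v_\mu=A(z)^{-1}E_+c$, so that $v_\mu\to v$ in $\Hc^{-1}$. Since $M$ is Lipschitz and $M(\lambda)=0$, the function $T(z)v_\mu=E_+M(z)c$ is $O(\mu)$ in every Sobolev norm. By Lemma \ref{lem-upper}, $v_\mu$ is bounded in $L^2$, so $v\in L^2$. Moreover $(L-z)v_\mu=(L_0-z)E_+M(z)c\to0$, so $Lv=\lambda v$. With \eqref{incl}, this proves the equality.

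\step Suppose that $v\in\Hc^s$ for some $s\in\N$. The Fourier coefficients of $v$ satisfy
\[
(kb-\lambda)v_k=-qkb\,(\Gamma v)_k,\qquad\text{where }\Gamma v\in H^{s+2}.
\]
For $\abs k$ large, $qkb/(kb-\lambda)$ and its derivatives are bounded uniformly in $k$, so these modes contribute an element of $\Hc^{s+2}$. For each of the remaining $k$, the function $kb-\lambda$ has finitely many zeros in $J$, all simple. The right-hand side vanishes at these points because $v_k\in L^2$. Hardy's inequality then gives $v_k\in H^{s+1}$. Hence $v\in\Hc^{s+1}$, and by induction $v\in\Hc^\infty$.
\end{proof}

We now write
\[
M(z)=(z-\lambda)M_1(z),\qquad M_1(z)=\int_0^1M'\big(\lambda+s(z-\lambda)\big)\,ds .
\]
All the derivatives of $M_1$ are bounded on $\Oc_\lambda$, and $M_1(\lambda)$ is invertible by \eqref{M-inv}. After shrinking $\Oc_\lambda$, all the derivatives of $M_1^{-1}$ are bounded as well. By \eqref{schur}, $T(z)$ is invertible for $z\in\overline{\Oc_\lambda}\setminus\{\lambda\}$. The points of the compact set $\Sigma$ are thus isolated, so $\Sigma$ is finite. By \eqref{incl} and Lemma \ref{lem-eig}, it is the set of real eigenvalues of $L$.

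\subsection{Proof of Theorem \ref{th-res}}

\step Let $\lambda\in\Sigma$ and $f\in\Hc^1$. By \eqref{schur} we have on $\Oc_\lambda$
\begin{equation}\label{res-near}
(L-z)^{-1}f=A(z)^{-1}\big(R_0(z)f+E_+c(z)\big),
\end{equation}
where
\[
c(z)=M_1(z)^{-1}\frac{d(z)}{z-\lambda},\qquad d(z)=E_-A(z)^{-1}R_0(z)f .
\]
By Lemma \ref{lem-free}, $d$ is continuous on $\overline{\Oc_\lambda}$ and bounded by $C\nr f_1$. Therefore the limit $P_\lambda f$ exists, and
\[
P_\lambda f=-A(\lambda)^{-1}E_+M_1(\lambda)^{-1}d(\lambda)\in\ker(L-\lambda).
\]
If $Lf=\lambda'f$, then $(L-z)^{-1}f=(\lambda'-z)^{-1}f$. So $P_\lambda$ is the identity on $\ker(L-\lambda)$ and vanishes on the other eigenspaces.

\step Now let $f\in\Hc^\infty$ with $P_\lambda f=0$, which means that $d(\lambda)=0$. By \eqref{cov} and Lemma \ref{lem-free} we have $\Vert\hS^jR_0(z)f\Vert_{-1}\lesssim\nr f_{j+1}$. By Proposition \ref{prop-weights}(iii), the derivatives of $d$ up to order $n+1$ are bounded on $\Oc_\lambda$ by $C\nr f_{n+2}$. Since
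\[
\frac{d(z)}{z-\lambda}=\int_0^1d'\big(\lambda+s(z-\lambda)\big)\,ds,
\]
the derivatives of $c$ up to order $n$ satisfy the same bound. Applying Proposition \ref{prop-weights}(iii) to \eqref{res-near}, we get
\[
\big\Vert\hS^n(L-z)^{-1}f\big\Vert_{-1}\lesssim\nr f_{n+2}\qquad\text{on }\Oc_\lambda .
\]

\step Let $\Oc$ be obtained by removing from $\C_+$ a smaller closed half-disc around each $\lambda\in\Sigma$. On $\overline\Oc$ the family $T$ is continuous and invertible, and it tends to $1$ at infinity. So $T^{-1}$ is bounded there, and hence admissible on $\Oc$. By Proposition \ref{prop-weights}(iii) and \eqref{cov},
\[
\big\Vert\hS^n(L-z)^{-1}f\big\Vert_{-1}\lesssim\sum_{j\leq n}\nr{R_0(z)(X-1)^jf}_{-1}\qquad\text{on }\Oc .
\]
By \eqref{kato1}, the right-hand side has an $L^2$ norm at most $C\nr f_n$ on every horizontal line. The last two estimates give \eqref{est-res}. If $\Sigma$ is empty, only the second one is needed. \qed

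\section{Decay in time}\label{sec-time}

For $f\in\Hc^\infty$ we set $Pf=\sum_\lambda P_\lambda f$ and $f^c=f-Pf$. Then $Pf^c=0$, and $\nr{f^c}_s\lesssim\nr f_s$ for $s\geq1$. It is therefore enough to prove Theorem \ref{th-main} when $Pf=0$. We make this assumption and set $\omega(t)=e^{-itL}f$. We write $\abs f_n$ for $\nr f_{n+2}$, or for $\nr f_n$ if $L$ has no real eigenvalue.

\subsection{Upper bounds}

\begin{lemma}\label{lem-S}
For $n\in\N$ we have
\[
\nr{S^n\omega}_{L^2(\R_+,\Hc^{-1})}+\sup_{t\geq0}\nr{S^n\omega(t)}_0\lesssim\abs f_n .
\]
\end{lemma}

\begin{proof}
The functions $S^n\omega$ grow at most exponentially. For $\Im z$ large, integration by parts gives
\[
i\int_0^\infty e^{itz}S^n\omega(t)\,dt=(-\hS-1)^n(L-z)^{-1}f .
\]
By Theorem \ref{th-res}, the right-hand side is holomorphic on $\C_+$ with values in $\Hc^{-1}$, and its $L^2$ norms on horizontal lines are at most $C\abs f_n$. The first bound follows from the Paley--Wiener theorem and the uniqueness of the Laplace transform.

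Since $[X,L_0]=L_0$ on $K$, we have $(\partial_t+iL_0)S=(S+1)(\partial_t+iL_0)$. Hence
\begin{equation}\label{eq-Sn}
(\partial_t+iL_0)S^n\omega=D_\theta g_n,\qquad g_n=-i(S+1)^n(qb\,\Gamma\omega).
\end{equation}
The function $g_n$ is a finite sum of terms $a(y)WS^j\omega$, where $j\leq n$, $a$ is supported in $J$ and $W$ is a weight. By the first bound, $\nr{g_n}_{L^2(\R_+,\Hc^1)}\lesssim\abs f_n$. Since $S^n\omega(0)=(-X)^nf$, the second bound follows from Duhamel's formula and \eqref{kato2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}, \textup{(i)} and \textup{(ii)}]
The operators $S$ and $X$ commute, and $t^n\partial_t^n=\prod_{j=0}^{n-1}(S+X-j)$. By Lemma \ref{lem-S},
\begin{equation}\label{Ln}
t^n\nr{L^n\omega(t)}_{-n}=\nr{t^n\partial_t^n\omega(t)}_{-n}\lesssim\sum_{j+l\leq n}\nr{X^jS^l\omega(t)}_{-n}\lesssim\abs f_n .
\end{equation}
Using \eqref{L-inv} $n$ times we get (i) for $t\geq1$. For $t\leq1$ it is contained in Lemma \ref{lem-S}.

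For $n=2$, \eqref{Ln} and \eqref{L-inv} also give $\nr{L\omega(t)}_{-2}\lesssim t^{-2}\abs f_2$ for $t\geq 1$. Since $L_0\omega=L\omega-qL_0\Gamma\omega$, the same bound holds for $\nr{D_\theta\omega(t)}_{-2}$. Writing $D_\theta\Gamma=\Gamma D_\theta+[D_\theta,\Gamma]$ we obtain
\begin{equation}\label{normal}
\nr{D_\theta\Gamma\omega(t)}_0\lesssim\jap t^{-2}\abs f_2 ,
\end{equation}
where for $t\leq1$ we have used the $L^2$ bound on $\omega$. Finally $\partial_t(e^{itL_0}\omega)=-ie^{itL_0}qb\,D_\theta\Gamma\omega$, and (ii) follows by integration.
\end{proof}

\subsection{A conserved pairing and lower bounds}

The following lemma is a polarized form of the conservation of Arnold's energy-Casimir functional. It does not use stability, and it also holds in the setting of Theorem \ref{th-wall}.

\begin{lemma}\label{lem-pair}
Let $h_0\in C^\infty(K)$ with $\Pi h_0=h_0$, and let $\tilde\omega(t)=e^{-itL}(qh_0)$. Let $h$ be the solution on $K$ of
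\[
(\partial_t+iL_0)h=-iL_0\Gamma\tilde\omega,\qquad h(0)=h_0 .
\]
Then $\tilde\omega=qh$. Moreover, for every smooth solution $\omega$ of \eqref{def-L} the quantity $\innp{h+\Gamma\tilde\omega}{\omega}$ does not depend on $t$.
\end{lemma}

\begin{proof}
We have $(\partial_t+iL_0)(qh-\tilde\omega)=0$ with vanishing initial data, so $\tilde\omega=qh$. Let $p=h+\Gamma\tilde\omega$. Then $\partial_th=-iL_0p$ and $\partial_t\tilde\omega=-iqL_0p$, so $\partial_tp=-i(1+\Gamma q)L_0p$ on $K$. It remains to observe that $(1+\Gamma q)L_0$ is the formal adjoint of $L$, and that taking this adjoint only requires an integration by parts in $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}, \textup{(iii)}]
\step Let $\Nc$ be the space of $f\in\Hc^\infty$ such that $Pf=0$ and $\omega_\infty=0$. We first prove that $\Nc=\{0\}$.

Let $f\in\Nc$, so that $\nr{\omega(t)}_0\to0$. Let $h_0$ be as in Lemma \ref{lem-pair}, with $P(qh_0)=0$. By \eqref{normal} applied to $\tilde\omega$, the function $h+\Gamma\tilde\omega$ is bounded in $L^2(K)$. The conserved pairing thus vanishes, and at $t=0$ this reads
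\[
\innp{h_0}{(1+q\Gamma)f}=0 .
\]
The condition $P(qh_0)=0$ defines a subspace of finite codimension, and $1+q\Gamma$ is injective. Therefore $\Nc$ is finite dimensional.

The definition of $P_\lambda$ gives $P_\lambda Lf=\lambda P_\lambda f$. For $f\in\Nc$ we also have $L\omega(t)\to0$ in $\Hc^{-1}$, and so does $e^{itL_0}L\omega=L_0e^{itL_0}\omega+e^{itL_0}qL_0\Gamma\omega$. Hence $\Nc$ is invariant under $L$. If $\Nc\neq\{0\}$ it contains an eigenvector, whose eigenvalue $z$ satisfies $\Im z<0$ since the solution goes to $0$. Then $-1$ is an eigenvalue of the compact operator $B_q(z)\Gamma$ on $L^2(\T\times\R)$. It is then an eigenvalue of the adjoint $\Gamma B_q(\bar z)$, and hence of $B_q(\bar z)\Gamma$. The corresponding eigenfunction belongs to $\Hc^0$, which contradicts Lemma \ref{lem-upper}.

\step Now let $f\neq0$ with $Pf=0$. Then $\nr{\omega(t)}_0\to\nr{\omega_\infty}_0>0$, so $\nr{\omega(t)}_0$ is bounded below. Since $PLf=0$, Lemma \ref{lem-S} shows that $\partial_t\omega$ is bounded in $L^2$. By the equation, so is $D_\theta\omega$. Moreover $X\omega=t\partial_t\omega-S\omega$ is $O(\jap t)$ in $L^2$, and $X$ is a non-vanishing multiple of $\partial_y$ on $K$. Thus $\nr{\omega(t)}_1\lesssim\jap t$. We conclude with the interpolation inequality $\nr\omega_0^{n+1}\leq\nr\omega_{-n}\nr\omega_1^n$.
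\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-vel}]
For $\omega$ supported in $K$, elliptic regularity and the identity $\Delta\psi=\omega$ give
\[
\nr u_{L^2(D)}\simeq\nr\omega_{-1}\qquad\text{and}\qquad\nr\psi_{L^2(D)}\simeq\nr\omega_{-2}.
\]
Outside a neighborhood of $K$, every derivative of $\psi$ is bounded by $C_n\nr\omega_{-n}$ for all $n$. Where $\chi=1$ we have $u\cdot\nabla\psi_0=b\,\partial_\theta\Gamma\omega$. All the statements now follow from Theorem \ref{th-main} and \eqref{normal}.
\end{proof}

\subsection{Examples of stable flows}

\begin{proof}[Proof of Proposition \ref{prop-ex}]
\step We apply Lemma \ref{lem-pair} with $\omega=\tilde\omega=qh$. The quantity
\[
Q=\int q\abs h^2+\innp{G\omega}\omega
\]
is conserved, and
\[
0\leq\innp{G\omega}\omega\leq\Lambda^{-1}\nr\omega_{L^2}^2\leq\Lambda^{-1}\nr q_\infty\int\abs q\abs h^2 .
\]
In both cases of (i) we deduce that $\abs Q\simeq\int\abs q\abs h^2$. Hence $\nr{\omega(t)}_{L^2}\lesssim\nr{h_0}_{L^2}$, and this extends to $h_0\in L^2(K)$ by density. If $L\omega=0$, then $\omega=qh$ with $h=-\Gamma\omega$. This gives $Q=0$, and so $\omega=0$.

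\step Let $\Phi(\zeta)=\sum_{n\in\mathbb Z}c_n\zeta^n$ be a conformal map from an annulus $\{1<\abs\zeta<R\}$ onto $D$. It is a diffeomorphism up to the boundary. The harmonic function $\psi_*=\ln\abs{\Phi^{-1}}$ has no critical point, and the period of the streamline $\{\psi_*=s\}$ is
\[
\int_{\{\psi_*=s\}}\frac{d\sigma}{\abs{\nabla\psi_*}}=2\pi\sum_{n\in\mathbb Z}n^2\abs{c_n}^2e^{2ns}.
\]
This function of $s$ is strictly convex, so it has at most one critical point. Let $F$ be smooth, non-decreasing and non-constant, with $F'$ supported in a compact subinterval of $]0,\ln R[$ which avoids this point.

For small $\varepsilon>0$, the implicit function theorem gives a solution of $\Delta\psi_0=\varepsilon F(\psi_0)$ with the boundary values of $\psi_*$. It converges to $\psi_*$ in $C^\infty(\overline D)$ as $\varepsilon\to0$. The corresponding steady flow satisfies \eqref{twist}, and it is stable since $q=\varepsilon F'(\psi_0)\geq0$. By Lemma \ref{lem-free}, $T(z)-1$ is of size $O(\varepsilon)$ uniformly in $z$. So there is no real eigenvalue, by \eqref{incl}.

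For a round annulus, and hence for nearby domains, the period has no critical point on $[0,\ln R]$. We can then argue in the same way with $F(s)=s$, using \eqref{B-wall} below in place of Lemma \ref{lem-free}.
\end{proof}

\section{Decay when the vorticity gradient reaches the walls}\label{sec-wall}

In this section $\overline D=\T\times J$, $\Gamma=\Pi G\Pi$ and $X=(b/b')\partial_y$. The field $X$ is now transversal to $\partial D$, so its commutator with $\Gamma$ produces boundary terms. We control them by using two negative norms.

We denote by $\nr\cdot_\flat$ the norm dual to $H^1_0(D)$, and by $\nr\cdot_\sharp$ the stronger norm dual to $H^1(D)$. The latter is equivalent to the $H^{-1}(\T\times\R)$ norm of the extension by zero. Let $\Mc$ be the space of $v\in H^{-1}(D)$ with $\Pi v=v$, endowed with $\nr\cdot_\flat$.

We have $G=G_D+\innp\cdot{h_*}h_*$, where $G_D$ is the Dirichlet Green operator and $h_*\in\Ec$ is harmonic with $\nr{\nabla h_*}_{L^2}=1$. Since $\Pi h_*$ vanishes on $\partial D$, the operator $\Gamma$ maps $\Mc$ to $H_0^1(D)$.

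Let $a\in C^\infty(J)$. We extend $a$ and $b$ smoothly and apply Lemma \ref{lem-free} on a slightly larger interval. Extending $g$ by zero in the first case and by reflection in the second, we get for $z\in\C_+$
\begin{equation}\label{B-wall}
\begin{aligned}
\nr{B_a(z)g}_\sharp&\lesssim\nr a_{C^1}\nr g_{H^1(D)}&&\text{for }g\in H_0^1(D),\\
\nr{B_a(z)g}_\flat&\lesssim\nr a_{C^1}\nr g_{H^1(D)}&&\text{for }g\in H^1(D).
\end{aligned}
\end{equation}
In the same way, $T(z)$ is a continuous family of Fredholm operators of index $0$ on $\Mc$ for $z\in\overline{\C_+}$, and it tends to $1$ at infinity. The estimates \eqref{kato1} and \eqref{kato2} hold with $\nr\cdot_\sharp$ in place of $\nr\cdot_{-1}$ and $H^1(D)$ in place of $\Hc^1$. Lemma \ref{lem-upper} and \eqref{incl} hold on $\Mc$ with the same proofs.

\begin{lemma}\label{lem-comm}
Let $v\in C^\infty(\overline D)$ with $\Pi v=v$. Then $[\partial_\theta,\Gamma]v\in H_0^1(D)$, and
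\[
\nr{[\partial_\theta,\Gamma]v}_{H^1(D)}\lesssim\nr v_\flat,\qquad\nr{[X,\Gamma]v}_{H^1(D)}\lesssim\nr v_\sharp+\nr{\partial_\theta v}_\sharp .
\]
\end{lemma}

\begin{proof}
The contribution of the term of rank one is estimated by an integration by parts, with no boundary term since $\Pi h_*$ vanishes on $\partial D$. It remains to consider $\varphi=G_Dv$.

For $Y=\partial_\theta$ or $Y=X$, the function $w=Y\varphi-G_DYv$ satisfies $\Delta w=[\Delta,Y]\varphi$ in $D$ and $w=Y\varphi$ on $\partial D$. Since $[\Delta,Y]$ is of order $2$,
\[
\nr w_{H^1(D)}\lesssim\nr v_\flat+\nr{Y\varphi}_{H^{1/2}(\partial D)} .
\]
For $Y=\partial_\theta$ the trace vanishes. This gives the first estimate, and also $\nr{\partial_\theta\varphi}_{H^1(D)}\lesssim\nr v_\flat+\nr{\partial_\theta v}_\flat$.

For $Y=X$ the trace is a smooth multiple of $\partial_n\varphi$. For $\zeta\in C^\infty(\overline D)$ we have
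\[
\int_{\partial D}\zeta\,\partial_n\varphi=\int_D\nabla\varphi\cdot\nabla\zeta-\int_Dv\zeta .
\]
We use this identity for $\zeta$, and for $\partial_\theta\zeta$ after an integration by parts in $\theta$. We obtain
\[
\abs{\int_{\partial D}\zeta\,\partial_n\varphi}+\abs{\int_{\partial D}\partial_\theta\zeta\,\partial_n\varphi}\lesssim\big(\nr v_\sharp+\nr{\partial_\theta v}_\sharp\big)\nr\zeta_{H^1(D)} .
\]
Thus $\partial_n\varphi$ and its tangential derivative are bounded in $H^{-1/2}(\partial D)$ by $C(\nr v_\sharp+\nr{\partial_\theta v}_\sharp)$. This is the required bound in $H^{1/2}(\partial D)$.
\end{proof}

The next lemma replaces Proposition \ref{prop-weights} at the first order.

\begin{lemma}\label{lem-wall}
Let $A(z)=T(z)+E$, where $E=\Pi E\Pi$ is a finite sum of operators $\innp\cdot{e'}e$ with $e,e'\in C_0^\infty(D)$. Assume that $A(z)^{-1}$ exists and is uniformly bounded on $\Mc$ for $z$ in an open set $\Oc\subset\C_+$. Let $g:\Oc\to C^\infty(\overline D)$ be holomorphic with $\Pi g=g$. Then $v=A^{-1}g$ satisfies on $\Oc$
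\[
\nr v_\sharp+\nr{\partial_\theta v}_\sharp+\big\Vert\hS v\big\Vert_\flat\lesssim\nr g_\sharp+\nr{\partial_\theta g}_\sharp+\big\Vert\hS g\big\Vert_\flat .
\]
\end{lemma}

\begin{proof}
By elliptic regularity, $v(z)$ is smooth on $\overline D$. From $v=g-B_q\Gamma v-Ev$ and \eqref{B-wall} we get
\[
\nr v_\sharp\lesssim\nr g_\sharp+\nr v_\flat\lesssim\nr g_\sharp .
\]
We apply this estimate to the equation
\[
A\partial_\theta v=\partial_\theta g-B_q[\partial_\theta,\Gamma]v-[\partial_\theta,E]v .
\]
With Lemma \ref{lem-comm} and the first line of \eqref{B-wall}, this gives the bound on $\nr{\partial_\theta v}_\sharp$. Finally, by \eqref{cov},
\[
A\hS v=\hS g-B_{Xq}\Gamma v-B_q[X,\Gamma]v-[X,E]v .
\]
The right-hand side is bounded in $\Mc$ by Lemma \ref{lem-comm} and the second line of \eqref{B-wall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-wall}]
\step We first check that $T(\lambda)$ is invertible on $\Mc$ for all $\lambda\in\R$. For $\lambda=0$, an element of the kernel of $1+q\Gamma$ belongs to $H^1(D)$ and to $\ker L$, so it vanishes.

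Suppose that $T(\lambda)$ is not invertible for some $\lambda\neq0$. We define $E_\pm$, $A$ and $M$ as in Section \ref{sec-res}, with functions in $C_0^\infty(D)$. Lemma \ref{lem-wall} applied to $g=E_+c$ shows that
\[
z\partial_zM(z)c=-E_-(\hS-X)A(z)^{-1}E_+c
\]
is bounded on $\Oc_\lambda$. Thus $M$ is Lipschitz, which is the only regularity used in the first step of the proof of Lemma \ref{lem-eig}. That step shows that $\lambda$ is an eigenvalue of $L$, a contradiction. Consequently $T(z)^{-1}$ is bounded on $\Mc$ uniformly in $z\in\overline{\C_+}$.

\step By density we can assume that $f\in C^\infty(\overline D)$. We apply Lemma \ref{lem-wall} with $E=0$, $\Oc=\C_+$ and $g=R_0(z)f$. By \eqref{cov}, \eqref{kato1} and the Paley--Wiener theorem,
\[
\int_0^\infty\Big(\nr\omega_\sharp^2+\nr{\partial_\theta\omega}_\sharp^2+\nr{S\omega}_\flat^2\Big)\,dt\lesssim\nr f_{H^1(D)}^2 .
\]
Since $S\Gamma\omega=\Gamma S\omega-[X,\Gamma]\omega$, Lemma \ref{lem-comm} shows that the functions $g_0$ and $g_1$ of \eqref{eq-Sn} have norms at most $C\nr f_{H^1(D)}$ in $L^2(\R_+,H^1(D))$. By \eqref{kato2},
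\[
\sup_{t\geq0}\Big(\nr{\omega(t)}_{L^2}+\nr{S\omega(t)}_{L^2}\Big)\lesssim\nr f_{H^1(D)} .
\]
The operators $T(0)^{-1}$ and $L_0^{-1}$ are bounded on $\Mc$, so
\[
t\nr{\omega(t)}_\flat\lesssim t\nr{L\omega(t)}_\flat=\nr{(S+X)\omega(t)}_\flat\lesssim\nr f_{H^1(D)} .
\]
Since $\nr u_{L^2(D)}^2=\innp{\Gamma\omega}\omega\lesssim\nr\omega_\flat^2$, the last two estimates give the theorem.
\end{proof}

\begin{thebibliography}{WZZh20}

\bibitem[Arn65]{Ar} V.~I. Arnold. Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid. \emph{Dokl. Akad. Nauk SSSR}, 162, 1965.

\bibitem[BCM24]{BCM} E.~Bru\`e, M.~Coti Zelati and E.~Marconi. Enhanced dissipation for two-dimensional Hamiltonian flows. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem[BCV19]{BCV} J.~Bedrossian, M.~Coti Zelati and V.~Vicol. Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations. \emph{Ann. PDE}, 5, 2019.

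\bibitem[BM15]{BM} J.~Bedrossian and N.~Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES}, 122, 2015.

\bibitem[CDG21]{CDG} P.~Constantin, T.~D. Drivas and D.~Ginsberg. Flexibility and rigidity in steady fluid motion. \emph{Comm. Math. Phys.}, 385, 2021.

\bibitem[FHR21]{FHR} E.~Faou, R.~Horsin and F.~Rousset. On linear damping around inhomogeneous stationary states of the Vlasov-HMF model. \emph{J. Dynam. Differential Equations}, 33, 2021.

\bibitem[GNRS20]{GNRS} E.~Grenier, T.~T. Nguyen, F.~Rousset and A.~Soffer. Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method. \emph{J. Funct. Anal.}, 278, 2020.

\bibitem[HS25]{HS} M.~Had\v zi\'c and M.~Schrecker. On quantitative linear gravitational relaxation. Preprint, 2025.

\bibitem[IJ22]{IJ22} A.~D. Ionescu and H.~Jia. Linear vortex symmetrization: the spectral density function. \emph{Arch. Ration. Mech. Anal.}, 246, 2022.

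\bibitem[IJ23]{IJ23} A.~D. Ionescu and H.~Jia. Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.}, 230, 2023.

\bibitem[Jia20]{Jia} H.~Jia. Linear inviscid damping in Gevrey spaces. \emph{Arch. Ration. Mech. Anal.}, 235, 2020.

\bibitem[JMP84]{JMP} A.~Jensen, E.~Mourre and P.~Perry. Multiple commutator estimates and resolvent smoothness in quantum scattering theory. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 41, 1984.

\bibitem[LZ19]{LZ} Z.~Lin and C.~Zeng. Metastability of Kolmogorov flows and inviscid damping of shear flows. \emph{Arch. Ration. Mech. Anal.}, 231, 2019.

\bibitem[Mou81]{Mo} E.~Mourre. Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.}, 78, 1981.

\bibitem[MZ24]{MZ} N.~Masmoudi and W.~Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.}, 199, 2024.

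\bibitem[Roy18]{Ro} J.~Royer. Local decay for the damped wave equation in the energy space. \emph{J. Inst. Math. Jussieu}, 17, 2018.

\bibitem[Tat13]{Ta} D.~Tataru. Local decay of waves on asymptotically flat stationary space-times. \emph{Amer. J. Math.}, 135, 2013.

\bibitem[WZZ18]{WZZ18} D.~Wei, Z.~Zhang and W.~Zhao. Linear inviscid damping for a class of monotone shear flow in Sobolev spaces. \emph{Comm. Pure Appl. Math.}, 71, 2018.

\bibitem[WZZ19]{WZZ19} D.~Wei, Z.~Zhang and W.~Zhao. Linear inviscid damping and vorticity depletion for shear flows. \emph{Ann. PDE}, 5, 2019.

\bibitem[WZZh20]{WZZhu} D.~Wei, Z.~Zhang and H.~Zhu. Linear inviscid damping for the $\beta$-plane equation. \emph{Comm. Math. Phys.}, 375, 2020.

\bibitem[Zil17]{Zi} C.~Zillinger. Linear inviscid damping for monotone shear flows. \emph{Trans. Amer. Math. Soc.}, 369, 2017.

\end{thebibliography}

\end{document}
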